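\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\sB}{\mathscr B}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title{Quantitative infinite mixing for skew products with semisimple fibers}
\author{Claude}
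\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study skew products over a subshift of finite type with a Gibbs measure, whose fiber is a non-compact semisimple Lie group. For almost every cocycle of slow growth, we show that topological transitivity implies a complete asymptotic expansion $\rho^n n^{-\ell/2}(c_0+c_1n^{-1}+\cdots)$ of the correlations of Schwartz observables. Here $\rho<1$, and $\ell$ is the exponent found by Bougerol for random walks with a density. The result also holds for almost every smooth cocycle of slow growth over an Anosov diffeomorphism. Over expanding maps, we obtain the expansion on explicit open sets of cocycles, under an accessibility condition.
\end{abstract}

\maketitle

\section{Introduction}

When a map $F$ preserves an infinite measure $\nu$, the correlations $\int (r\circ F^n)\,\overline s\dd\nu$ of localized observables usually tend to zero, and the basic problem is to find their asymptotics. The system is \emph{Krickeberg mixing} if, after multiplication by a sequence independent of $r$ and $s$, they converge to $\nu(r)\nu(\overline s)$. The main examples are extensions $F(x,g)=(\sigma x,f(x)g)$ of a hyperbolic map $\sigma$ by a non-compact group $G$. For these, the problem amounts to a local limit theorem for the products $f(\sigma^{n-1}x)\cdots f(x)$.

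For abelian fibers there is a detailed theory. Giulietti, Hammerlindl and Ravotti \cite{GHR} treat $G=\R$ under an accessibility assumption. They obtain a complete expansion over one-sided shifts, and the leading term with a rate over two-sided shifts; see also \cite{DNP,FP}. Ceki\'c, Lefeuvre and Mu\~noz-Thon \cite{CLM} prove complete expansions over Anosov flows when the fiber is the product of $\Z^d$ with a compact group. Gomez and Terhesiu prove a local limit theorem for infinite dihedral groups \cite{GT2} and ratio limit theorems for other groups \cite{GT1}. For transitive extensions by non-amenable discrete groups, Stadlbauer \cite{Sta} showed that returns are exponentially rare.

The subject of this paper is the case of a non-compact \emph{semisimple} Lie group, such as $\mathrm{SL}_m(\R)$. The model is a theorem of Bougerol \cite{Bou}: a non-degenerate random walk on $G$ whose steps have a density is in a given ball at time $n$ with probability asymptotic to $C\rho^nn^{-\ell/2}$, where $\ell$ depends only on $G$. Removing the density is difficult even for independent steps. Kogler \cite{Kog}, building on \cite{Bg,BISG}, did so on the symmetric space of $G$, for symmetric laws close to the identity which satisfy a strong Diophantine condition. A dynamical cocycle has no density, no independence and no symmetry. We prove that Bougerol's law nevertheless holds for almost every transitive cocycle of slow growth, on the group itself and to all orders.

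As in \cite{GHR}, the proof takes the Fourier transform along the fibers and studies twisted transfer operators. Two things change. First, the main term is exponentially small, so the superpolynomial bound at high frequency which accessibility provides is of no use. Second, the twisted operators act on infinite dimensional representations, inside which the dynamics moves the frequency. We handle both through an approximate integration by parts formula for the law of the cocycle. This formula loses derivatives, but we show that it still implies a Lasota--Yorke inequality in every representation of moderate growth.

Several ingredients have known sources. The use of the Plancherel formula near the quasi-regular representation is due to Bougerol. The second moment argument in \S\ref{sec:random} is in the spirit of work on randomly perturbed iterated function systems \cite{PSS}, and \S\ref{sec:expanding} adapts Tsujii's argument for virtually expanding maps \cite{Tsu}. The spaces $B_j$ below are modeled on Dolgopyat's norms \cite{Dol}, the perturbation argument on \cite{KL}, and Lemma \ref{lem:blender} on blenders \cite{BD}.

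\subsection{Organization of the paper}
Section \ref{sec:results} contains the definitions and the main results. In Section \ref{sec:ibp} we prove the integration by parts formula, and in Section \ref{sec:transfer} we deduce the Lasota--Yorke inequality. Section \ref{sec:flag} concerns the dynamics on the flag manifold and Section \ref{sec:eigen} the leading eigenvalue. The expansion over one-sided shifts is proved in Section \ref{sec:fourier}, and Section \ref{sec:reduction} reduces two-sided shifts to that case. Section \ref{sec:proofs} completes the proofs.

\section{Statement of the main results}\label{sec:results}

\subsection{Skew products and their perturbations}
Let $\sigma\colon\Sigma\to\Sigma$ be an infinite, topologically mixing, two-sided subshift of finite type, with the metric $d_\theta(x,y)=\theta^{\min\{|i|:\,x_i\ne y_i\}}$. Let $\mu$ be the Gibbs measure of a H\"older potential. We write $X$ for the one-sided shift, and keep the symbols $\sigma,d_\theta,\mu$ on it.

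Let $G$ be a connected, non-compact, semisimple Lie group with finite center, Lie algebra $\fg$ and dimension $d$. Set
\[
\ell=\operatorname{rank}_\R G+2\,\#\{\text{indivisible positive restricted roots}\}.
\]
Thus $\ell=3$ in rank one, and $\ell=m^2-1$ for $\mathrm{SL}_m(\R)$. A Cartan involution determines a maximal compact subgroup $K$, an inner product on $\fg$ and a right-invariant distance on $G$. We write $\|g\|=\|\Ad g\|=\|\Ad g^{-1}\|$, so that $\dist(gg_1,gg_2)\le\|g\|\dist(g_1,g_2)$.

A \emph{cocycle} is a Lipschitz map $f\colon\Sigma\to G$. The skew product
\[
F\colon\Sigma\times G\to\Sigma\times G,\qquad F(x,g)=(\sigma x,f(x)g),
\]
preserves $\nu=\mu\times\mathrm{Haar}$. It is \emph{transitive} if $\bigcup_{n\ge0}F^n(O)$ is dense for every non-empty open set $O$. Put
\[
f_n(x)=f(\sigma^{n-1}x)\cdots f(x),\qquad \gr(f)=\lim_{n\to\infty}\frac1n\log\max_x\|f_n(x)\|.
\]
The condition $\gr(f)<\delta$ is open, and is a form of fiber bunching.

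For an admissible word $w$ of length $2m+1$, let $\chi_w$ be the indicator of the cylinder $[w]$ on the coordinates $|i|\le m$. Let $\omega=(\omega_w)$ be independent vectors in $\fg$ with a common smooth density which is positive exactly on the open unit ball. Fix $\varepsilon_*>0$ such that $\exp$ is a diffeomorphism on the ball of radius $2\varepsilon_*$, and define
\begin{equation}\label{eq:noise}
f^\omega(x)=\exp\Big(\varepsilon_*\sum_{m\ge1}e^{-m^2}\sum_{|w|=2m+1}\chi_w(x)\,\omega_w\Big)f(x).
\end{equation}
A property holds for \emph{almost every cocycle} if, for every $f$, it holds for $f^\omega$ almost surely. This is a multiplicative form of prevalence \cite{HSY}, and it implies density.

Suppose that $\Sigma$ codes a transitive $C^\infty$ Anosov diffeomorphism of a closed connected manifold. We then use in \eqref{eq:noise} the smooth functions $\chi_w$ of Lemma \ref{lem:cutoff}. With this choice $f^\omega$ is $C^\infty$ whenever $f$ is, which defines \emph{almost every smooth cocycle}.

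\subsection{The observables}
Let $\Xi$ be the Harish-Chandra function of $G$. For $v\in C^\infty(G)$ put
\[
\|v\|_{p,j}=\max_D\,\sup_{g}\ \Xi(g)^{-1}(1+\log\|g\|)^p\,|Dv(g)|,
\]
where $D$ runs over the products of at most $j$ left- or right-invariant vector fields from a fixed basis. The Harish-Chandra Schwartz space $\mathscr S$ consists of the functions for which all these norms are finite. It contains $C_c^\infty(G)$, embeds in $L^2(G)$, and is a Fr\'echet algebra under convolution \cite[Chapter 7]{Wal}.

Let $\mathscr L$ be the space of maps $\Phi\colon\Sigma\times\Sigma\to\mathscr S$ which are Lipschitz for every $\|\cdot\|_{p,j}$. We write $\|\Phi\|_{\theta,p,j}$ for the sum of the corresponding supremum and Lipschitz constant. We study
\[
I_n(\Phi)=\int_\Sigma\Phi\big(x,\sigma^nx,f_n(x)\big)\dd\mu(x).
\]
These integrals include the correlations. Indeed, for Lipschitz $r,s\colon\Sigma\to\mathscr S$,
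\begin{equation}\label{eq:corr}
\int(r\circ F^n)\,\overline s\dd\nu=I_n(\Phi),\qquad\text{where}\quad \Phi(x,y,g)=\int_Gr(y,gg')\,\overline{s(x,g')}\dd g'.
\end{equation}

\subsection{Asymptotics of correlations}

\begin{bigthm}\label{thm:A}
There exists $\delta>0$, depending only on $G$ and $(\Sigma,\theta,\mu)$, such that the following holds for almost every cocycle $f$. If $\gr(f)<\delta$ and $F$ is transitive, then there are $\rho\in(0,1)$ and linear functionals $c_0,c_1,\dots$ on $\mathscr L$ such that, for every $J\ge0$ and suitable constants $C_J$ and $p_J$,
\begin{equation}\label{eq:main}
\Big|\rho^{-n}n^{\ell/2}\,I_n(\Phi)-\sum_{j<J}c_j(\Phi)\,n^{-j}\Big|\le C_J\,\|\Phi\|_{\theta,p_J,d+8}\;n^{-J}
\end{equation}
for all $\Phi\in\mathscr L$ and $n\ge1$. Moreover, $c_0(\Phi)>0$ whenever $\Phi\ge0$ and $\Phi\neq0$.

There is an open set of cocycles, accumulating at the trivial one, on which the hypotheses hold almost everywhere. Both statements also hold for almost every smooth cocycle over a transitive Anosov diffeomorphism, with any Gibbs measure.
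\end{bigthm}

By \eqref{eq:corr}, the conclusion implies that $F$ is topologically mixing, so transitivity is necessary. Our second result has no exceptional set.

\begin{bigthm}\label{thm:B}
Let $T$ be a $C^\infty$ expanding map of a closed connected manifold $V$, with smooth invariant probability $\mu$. Let $a\colon V\to\fg$ be a smooth function with $\int a\dd\mu=0$ whose sums over periodic orbits span $\fg$. There exist $\varepsilon_0>0$ and a $C^1$ neighborhood of $a$ such that, for every smooth $a'$ in this neighborhood and every $0<\varepsilon<\varepsilon_0$, the cocycle $f=\exp(\varepsilon a')$ satisfies \eqref{eq:main} for all Lipschitz $\Phi\colon V\times V\to\mathscr S$. Again $\rho<1$, and $c_0$ has the same positivity property.
\end{bigthm}

By the Liv\v sic theorem, the spanning condition holds whenever the abelian skew product $(x,t)\mapsto(Tx,t+a(x))$ has an accessible natural extension. For example, one can take $Tx=2x \bmod 1$, $G=\mathrm{SL}_2(\R)$ and
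\[
a(x)=\begin{pmatrix}\cos2\pi x&\sin2\pi x\\ \cos6\pi x&-\cos2\pi x\end{pmatrix};
\]
the sums over the orbits of $0$, $1/3$ and $1/7$ span $\fg$.

We note three consequences of \eqref{eq:main}.
\begin{enumerate}
\item The law of $f_n$, multiplied by $\rho^{-n}n^{\ell/2}$, converges vaguely to a Radon measure of full support on $G$.
\item The rescaled correlations converge, but not to a multiple of $\nu(r)\nu(\overline s)$, since the limit is finite on the non-integrable positive function $r=\Xi^{3/2}\in\mathscr S$. So the product form of Krickeberg mixing fails, and \eqref{eq:main} replaces it.
\item For $G=\mathrm{SL}_2(\R)$ and every $t>1$, we have $\int\|f_n\|_{\mathrm{HS}}^{-t}\dd\mu\sim C_t\,\rho^nn^{-3/2}$, where $\|\cdot\|_{\mathrm{HS}}$ is the Euclidean matrix norm. The rate does not depend on $t$.
\end{enumerate}

\medskip\noindent\textbf{Remark.}
The closest results are those of Bougerol \cite{Bou} and Kogler \cite{Kog}. They concern independent steps and give the leading term, with a relative error $O(1/n)$ under further hypotheses in \cite{Kog}. We know of no earlier exact asymptotics of this kind for cocycles which are not locally constant. Transitive extensions close to the trivial one were constructed in \cite{MNT}. Our theorems do not cover finitely supported random walks, which may lie in the exceptional set of Theorem \ref{thm:A}. We also leave open the optimal value of $\delta$, and whether accessibility can replace genericity in Theorem \ref{thm:A}.

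\section{An integration by parts formula}\label{sec:ibp}

\subsection{Smoothing cocycles}
Fix $q=d+6$. A \emph{monomial} is a product $D$ of right-invariant vector fields from a fixed orthonormal basis of $\fg$. The norm $\|\Phi\|_{C^j}$ is the maximum of $\|D\Phi\|_\infty$ over monomials of order at most $j$.

\begin{definition}
A cocycle is \emph{$(\delta,\gamma)$-smoothing} if $\max_x\|f_n(x)\|\ll e^{\delta n}$ and
\begin{equation}\label{eq:ibp}
|I_n(D\Phi)|\ll e^{\delta n}\|\Phi\|_\infty+e^{-\gamma n}\|\Phi\|_{C^{q+1}}
\end{equation}
for all $n$, all monomials $D$ of order at most $q$, and all $\Phi(x,y,g)$ which depend on $x,y$ only through the coordinates $|i|\le\gamma n$. The same definition applies on $X$.
\end{definition}

Constants implied by $\ll$ may depend on the cocycle, but not on $n$ or on the functions being estimated. In exponents, the constants in $O(\gamma n)$ depend only on $G$ and the base system, and those in $O(\delta n)$ may also depend on $\gamma$. The phrase ``$\delta$ is small'' means small in terms of $G$, the base system and $\gamma$.

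The set $\{\|g\|\le R\}$ has Haar measure $\ll R^d$. For $0<t\le1$ we fix smooth probability densities $\zeta_t$ on $G$, supported within distance $t$ of the identity, with $\|\zeta_t\|_{C^j}\ll t^{-d-j}$.

\begin{lemma}\label{lem:cutoff}
Consider a transitive Anosov diffeomorphism or an expanding map, with a Markov partition and a Gibbs measure. For each cylinder $[w]$ on the coordinates $|i|\le m$ there is a smooth function $\chi_w$ with values in $[0,1]$ and $\|\chi_w\|_{C^j}\ll e^{O_j(m)}$, whose lift to the shift vanishes off $[w]$. Moreover, $\sum_w\chi_w=1$ outside a set $\mathcal E_m$ of measure $\ll e^{-m}$ which depends only on the coordinates $|i|\le C_0m$, for a fixed integer $C_0\geq1$.
\end{lemma}

\begin{proof}
The boundary $\partial$ of the partition is the union of a forward invariant and a backward invariant proper closed set \cite{Bow}. (The second is absent in the expanding case.) A point within distance $r$ of $\partial$ therefore avoids a fixed cylinder during $c\log(1/r)$ forward or backward iterates. By the Gibbs property, such points have measure $\ll r^{c'}$.

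Let $O_w$ be the open set of points whose iterates lie in the interiors of the rectangles prescribed by $w$. By mollification, choose $\chi_w$ supported in $O_w$ and equal to $1$ at distance at least $e^{-Cm}$ from its complement. For large $C$, if $\sum_w\chi_w\ne1$ at a point, then one of its iterates of order $|i|\le m$ is within $e^{-Cm/2}$ of $\partial$. For large $C_0$, the same holds, with twice the distance, on the whole cylinder $|i|\le C_0m$ around that point. The union of these cylinders has measure $\ll me^{-c'Cm/2}\ll e^{-m}$.
\end{proof}

\subsection{Random cocycles}\label{sec:random}

\begin{proposition}\label{prop:random}
There are $\gamma>0$ and $C_1\ge1$, depending only on $G$ and the base system, such that for every $\delta>0$ almost every cocycle with $\gr(f)<\delta$ is $(C_1\delta,\gamma)$-smoothing. The same holds for almost every smooth cocycle.
\end{proposition}

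In the symbolic case, take $\mathcal E_m=\emptyset$ and $C_0=1$. Given $n$, let $m=\lceil n^{1/3}\rceil$ and write $w_i(x)=x_{i-m}\cdots x_{i+m}$. Call a pair $(x,x')$ \emph{good} if there is $i\in[0,n)$ such that $\sigma^ix\notin\mathcal E_m$ and $w_i(x)$ occurs exactly once among the $2n$ words $w_j(x),w_j(x')$, $0\le j<n$.

\begin{lemma}\label{lem:good}
The pairs which are not good have $\mu\times\mu$-measure $\ll e^{-cn}$, where $c>0$ depends only on the base system.
\end{lemma}

\begin{proof}
Fix $x'$. Call \emph{sites} the multiples of $(2C_0+1)m$ in $[0,n)$, and let $s\asymp n/m$ be their number. If $(x,x')$ is not good, each site $i$ is of one of two types:
\begin{enumerate}
\item $\sigma^ix\in\mathcal E_m$, or $w_i(x)=w_j(x')$ for some $j$, or $w_i(x)=w_j(x)$ for some $j<i$;
\item $w_i(x)=w_j(x)$ for some $j>i$.
\end{enumerate}
By the Gibbs property, conditioning on coordinates to one side of a cylinder multiplies its measure by at most a constant. For fixed $j<i$, the equation $w_i(x)=w_j(x)$ determines $w_i(x)$ from the coordinates below $i-m$, even if the two words overlap. So type (1) has probability $\ll ne^{-c'm}$ given the coordinates below $i-C_0m$, and these coordinates decide which earlier sites are of type (1). The same bound holds for type (2), reading from right to left. At least half of the sites have the same type. The total probability is thus at most $2^{s+1}(Cne^{-c'm})^{s/2}\ll e^{-cn}$.
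\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:random}]
The map $\omega\mapsto f^\omega$ is continuous from the product topology to the uniform one. So $\{\gr(f^\omega)<\delta\}$ is a countable union of open sets $\Omega'$, each defined by finitely many coordinates, on which $\|f_n^\omega\|\ll e^{\delta n}$ uniformly. We condition on one such set, take $n$ large, and write $f$ for $f^\omega$.

Let $t=e^{-\gamma n}$ and $\zeta^x(g)=\zeta_t(gf_n(x)^{-1})$. Let $D$ be a monomial of order at most $q$. For every pair $(x,x')$,
\[
|\langle D\zeta^x,D\zeta^{x'}\rangle_{L^2(G)}|=|\langle D^*D\zeta^x,\zeta^{x'}\rangle|\ll e^{O(\gamma n)}.
\]
Suppose the pair is good, with index $i$ and word $w=w_i(x)$. Fix all the variables except $\omega_w$. Then $f_n(x')$ is fixed, and
\[
f_n(x)=g_1\exp\big(Y+\varepsilon_*e^{-m^2}\omega_w\big)g_2
\]
with $g_1,g_2,Y$ fixed, $|Y|\le\varepsilon_*$ and $\|g_1\|\ll e^{\delta n}$. Thus $f_n(x)$ has a smooth density $\psi$ with $\|\psi\|_{C^{2q}}\ll e^{O(\delta n)+O(m^2)}\ll e^{O(\delta n)}$, because $m^2=o(n)$. The average of $\zeta^x$ over $\omega_w$ is $\zeta_t*\psi$, which satisfies the same bound. Hence $|\mathbb E\langle D\zeta^x,D\zeta^{x'}\rangle|\ll e^{O(\delta n)}$ for good pairs.

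For cylinders $U,U'$ on the coordinates $|i|\le\gamma n$, put $\zeta_{U,U'}=\int_{U\cap\sigma^{-n}U'}\zeta^x\dd\mu(x)$. Lemma \ref{lem:good} gives
\[
\mathbb E\|D\zeta_{U,U'}\|_2^2\ll e^{O(\delta n)}\mu(U\cap\sigma^{-n}U')^2+e^{O(\gamma n)-cn}.
\]
There are $e^{O(\gamma n)}$ pairs $(U,U')$, and each $\zeta_{U,U'}$ is supported in a set of measure $\ll e^{O(\delta n)}$. For small $\gamma$, the Cauchy--Schwarz inequality therefore yields
\[
\mathbb E\sum_{U,U'}\|D\zeta_{U,U'}\|_1\ll e^{O(\delta n)}.
\]
By Markov's inequality and the Borel--Cantelli lemma, a bound of the same form holds almost surely for all $n$ and $D$. Finally,
\[
I_n(D\Phi)=\sum_{U,U'}\int_GD\Phi(U,U',g)\,\zeta_{U,U'}(g)\dd g+O\big(t\|\Phi\|_{C^{q+1}}\big),
\]
and integration by parts proves \eqref{eq:ibp}.
\end{proof}

\subsection{Cocycles over expanding maps}\label{sec:expanding}

\begin{proposition}\label{prop:expanding}
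Let $T$ and $a$ be as in Theorem \ref{thm:B}. There are $\gamma>0$ and a $C^1$ neighborhood of $a$ with the following property. For every $\delta>0$ there is $\varepsilon_0>0$ such that, for smooth $a'$ in the neighborhood and $0<\varepsilon<\varepsilon_0$, the lift of $f=\exp(\varepsilon a')$ to $X$ is $(\delta,\gamma)$-smoothing.
\end{proposition}

\begin{proof}
Let $e^{-u}$ be the Jacobian of $T$ with respect to $\mu$, so that $\sum_{Ty=x}e^{u(y)}=1$. Let $S_nu$ denote its Birkhoff sums. Use a metric on $V$ which $T$ expands in one step. Represent the vertical vector $\varepsilon Yg$ at $g$ by $Y\in\fg$, and give it length $|Y|$. As $\varepsilon\to0$ and $a'\to a$, the derivative of $F$ on $V\times G$ then converges uniformly to $(v,Y)\mapsto(\mathrm dT\,v,\,Y+\mathrm da(v))$. Define
\[
\Theta_n=\sup_{x,\,|\varsigma|=1}\ \sum_{T^ny=x}e^{S_nu(y)}\,\big|(\mathrm d_yF^n)^*\varsigma\big|^{-2q},
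\]
where $\varsigma=(\xi,\eta)\in T_x^*V\times\fg^*$.

\smallskip\noindent\emph{Step 1: for the limiting derivative, $\Theta_n\to0$.}
Along a backward orbit, covectors evolve by $(\xi,\eta)\mapsto(\mathrm dT^*\xi+\mathrm da_\eta,\eta)$, where $a_\eta=\langle\eta,a\rangle$. For large $R$, the cone $|\xi|>R|\eta|$ is invariant and its elements grow exponentially. As $\eta$ is constant, the images of unit covectors stay bounded away from zero.

We claim that every non-zero covector enters the cone along some branch. Suppose that $(\xi,\eta)$ at $x$ does not. Then $\eta\ne0$, and the series $\alpha=\sum_{i\ge1}\mathrm d(a_\eta\circ T^{-i})$ equals $-\xi$ at $x$ for every infinite inverse branch. It is likewise independent of the branch at every preimage of $x$. These preimages are dense, so $\alpha$ is a well defined continuous closed form on $V$, and $T^*\alpha=\alpha+\mathrm da_\eta$. On the universal cover, $T$ lifts to a map $\tilde T$ with contracting inverse, and $\alpha$ has the primitive $\sum_i[a_\eta(\tilde T^{-i}y)-a_\eta(\tilde T^{-i}y_0)]$. This primitive grows at most logarithmically, so the periods of $\alpha$ vanish. Hence $a_\eta=v\circ T-v+\mathrm{const}$ for some $v$. The constant is zero because $\int a\dd\mu=0$. This contradicts the spanning condition.

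By compactness, the cone is entered within a bounded number of steps with probability bounded below. So the branches which have not entered it by time $n/2$ have exponentially small weight, and $\Theta_n\to0$.

Fix $n_0$ and a neighborhood of $a$ such that $\Theta_{n_0}<1/4$ for the true map $F$, for all $a'$ in the neighborhood and all small $\varepsilon$.

\smallskip\noindent\emph{Step 2: a Sobolev estimate.}
Let $L\varphi(x,g)=\sum_{Ty=x}e^{u(y)}\varphi(y,f(y)^{-1}g)$. This operator contracts $L^1(\nu)$, and $L^*\psi=\psi\circ F$. We use properly supported pseudodifferential operators on $V\times G$ which commute with right translations. Since this action is cocompact, the usual calculus holds with global Sobolev bounds \cite{Shu}.

Choose $Q_\pm$ with principal symbols $|\varsigma|^{\pm q}$ and kernels supported close to the diagonal, and put $Q=Q_+L^{n_0}Q_-$. The map $F^{n_0}$ is a finite covering. So $QQ^*$ is pseudodifferential of order zero, and its principal symbol is the sum in the definition of $\Theta_{n_0}$. G\aa rding's inequality gives $\|Q^*\psi\|_2\le\frac12\|\psi\|_2+C\|\psi\|_{H^{-1/2}}$. As $Q$ is bounded on every Sobolev space,
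\[
\|Q\psi\|_2^2\le\|Q^*Q\psi\|_2\|\psi\|_2\le\big(\tfrac12\|Q\psi\|_2+C\|\psi\|_{H^{-1/2}}\big)\|\psi\|_2 .
\]
It follows that $\|Q\psi\|_2\le\frac35\|\psi\|_2+C\|\psi\|_{H^{-1/2}}$. Now $Q_-Q_+-1$ has order $-1$, and $\|\varphi\|_{H^{q-1/2}}\le t\|\varphi\|_{H^q}+C_t\|\varphi\|_1$ for every $t>0$. Therefore $\|Q_+L^{n_0}\varphi\|_2\le\frac23\|Q_+\varphi\|_2+C\|\varphi\|_1$. By iteration,
\begin{equation}\label{eq:sob}
\|L^n\varphi\|_{H^q}\ll(2/3)^{n/n_0}\|\varphi\|_{H^q}+\|\varphi\|_1 .
\end{equation}
The exponential rate is independent of $\varepsilon$ and $a'$.

\smallskip\noindent\emph{Step 3: conclusion.}
Apply Lemma \ref{lem:cutoff} with $m=\lfloor\gamma n\rfloor$. Put $\varphi_w(x,g)=\chi_w(x)\zeta_t(g)$ with $t=e^{-2\gamma n}$. Since $\|f_n\|\le e^{O(\varepsilon n)}$, for small $\varepsilon$ we have
\[
I_n(D\Phi)=\sum_w\int D\Phi([w],y,g)\,L^n\varphi_w(y,g)\dd\nu+O\big(e^{-\gamma n}\|\Phi\|_{C^{q+1}}\big).
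\]
Here $\sum_w\|\varphi_w\|_1\le1$ and $\sum_w\|\varphi_w\|_{H^q}\ll e^{O(\gamma n)}$. If $\gamma$ is small in terms of $n_0$, then \eqref{eq:sob} gives $\sum_w\|L^n\varphi_w\|_{H^q}\ll1$. The supports of these functions have measure $\ll e^{O(\varepsilon n)}$. Integration by parts thus bounds the sum above by a multiple of $e^{O(\varepsilon n)}\|\Phi\|_\infty$.
\end{proof}

\section{Transfer operators and smooth vectors}\label{sec:transfer}

In Sections \ref{sec:transfer}--\ref{sec:fourier}, $f\colon X\to G$ is a $(\delta,\gamma)$-smoothing cocycle over the one-sided shift, and $\delta$ is small. After increasing $\theta$, we may assume that the potential $u$ of $\mu$ is Lipschitz and satisfies $\sum_{\sigma y=x}e^{u(y)}=1$; see \cite{PP}. If $w$ is a word of length $n$ and both $wx$ and $wx'$ are admissible, changing one factor at a time gives
\begin{equation}\label{eq:dist}
\dist\big(f_n(wx),f_n(wx')\big)\le\operatorname{Lip}(f)\sum_{i\ge1}\theta^i\max\|f_{i-1}\|\;d_\theta(x,x')\ll d_\theta(x,x').
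\end{equation}

\subsection{Twisted transfer operators}
Let $\pi$ be a strongly continuous representation of $G$ on a Banach space $E$, with $\|\pi(g)\|\le\|g\|^q$. All constants in this section are independent of $\pi$. Let $E^j$ be the space of $C^j$ vectors, with the norm $\|v\|_j=\max\|\mathrm d\pi(D)v\|$, taken over monomials of order at most $j$. We use only $j\le q+1$. We have $\|\pi(g)v\|_j\ll\|g\|^{q+j}\|v\|_j$. For $g$ in a bounded set, we also have $\|\pi(g)v-v\|_{j-1}\ll\dist(g,e)\|v\|_j$.

For $j\ge1$, let $B_j$ be the space of functions $\varphi\colon X\to E^j$ with
\[
\|\varphi\|_{B_j}=\|\varphi\|_{\infty,j}+\sup_{x\ne x'}\frac{\|\varphi(x)-\varphi(x')\|_{j-1}}{d_\theta(x,x')}<\infty,\qquad \|\varphi\|_{\infty,j}=\sup_x\|\varphi(x)\|_j .
\]
The twisted transfer operator is
\[
\cL\varphi(x)=\sum_{\sigma y=x}e^{u(y)}\pi(f(y))\varphi(y).
\]
Compare the terms of $\cL^n\varphi(x)$ and $\cL^n\varphi(x')$, using \eqref{eq:dist} and the bounded distortion of $S_nu$. This gives $\|\cL^n\varphi\|_{\infty,j}\ll e^{O(\delta n)}\|\varphi\|_{\infty,j}$ and
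\begin{equation}\label{eq:basic}
\|\cL^n\varphi\|_{B_j}\ll e^{O(\delta n)}\big(\theta^n\|\varphi\|_{B_j}+\|\varphi\|_{\infty,j}\big).
\end{equation}

\begin{lemma}\label{lem:key}
There is $\gamma_1>0$, depending only on $\gamma$ and the base system, such that
\[
\|\cL^n\varphi\|_{B_q}\ll e^{O(\delta n)}\big(\|\varphi\|_{\infty,0}+e^{-\gamma_1n}\|\varphi\|_{B_{q+1}}\big).
\]
\end{lemma}

\begin{proof}
Choose a point in each cylinder on the coordinates $i\le\gamma n$, and let $\bar x$ be the point chosen in the cylinder of $x$. Let $D$ have order at most $q$. Choose a unit functional $v^*_{\bar y}\in E^*$ whose value at $\mathrm d\pi(D)\cL^n\varphi(\bar y)$ is the norm of that vector. By \eqref{eq:basic} and duality,
\[
\int\|\mathrm d\pi(D)\cL^n\varphi\|\dd\mu=\int v^*_{\overline{\sigma^nx}}\big(\mathrm d\pi(D)\pi(f_n(x))\varphi(\bar x)\big)\dd\mu(x)+O\big(e^{O(\delta n)}\theta^{\gamma n}\|\varphi\|_{B_{q+1}}\big).
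\]
The integral on the right is $I_n(D'\Phi)$, where $D'$ is $D$ with its factors reversed and
\[
\Phi(x,y,g)=\chi(g)\,v^*_{\bar y}\big(\pi(g)\varphi(\bar x)\big).
\]
Here $\chi$ equals $1$ near the range of $f_n$, is supported in $\{\|g\|\ll e^{\delta n}\}$, and has bounded $C^{q+1}$ norm. So \eqref{eq:ibp} gives, for some $c>0$,
\begin{equation}\label{eq:L1}
\int\|\cL^n\varphi(x)\|_q\dd\mu\ll e^{O(\delta n)}\big(\|\varphi\|_{\infty,0}+e^{-cn}\|\varphi\|_{B_{q+1}}\big).
\end{equation}
Next,
\[
\|\cL^{2n}\varphi(x)\|_q\ll e^{O(\delta n)}\sum_{\sigma^ny=x}e^{S_nu(y)}\|\cL^n\varphi(y)\|_q .
\]
The function $y\mapsto\|\cL^n\varphi(y)\|_q$ has Lipschitz norm at most $\|\cL^n\varphi\|_{B_{q+1}}$. By the spectral gap of the scalar transfer operator, $\|\cL^{2n}\varphi\|_{\infty,q}$ therefore satisfies the bound in \eqref{eq:L1}, with a smaller $c$. Apply \eqref{eq:basic} to $n$, $n+1$ or $n+2$ further iterates to conclude.
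\end{proof}

\subsection{A Lasota--Yorke inequality}
We now remove the loss of derivatives by changing the norm. Fix a real function $\chi\in C^\infty_c(\fg)$ with integral one and vanishing moments of orders $1,\dots,q$. Put $\mathcal S_tv=\int\chi(Y)\pi(\exp tY)v\dd Y$. Differentiation of the kernel and Taylor's formula give, for $0\le i\le j\le q+1$ and $t\le1$,
\begin{equation}\label{eq:smooth}
\|\mathcal S_tv\|_j\ll t^{i-j}\|v\|_i,\qquad\|v-\mathcal S_tv\|_i\ll t^{j-i}\|v\|_j .
\end{equation}
The same bounds hold on the spaces $B_j$.

\begin{proposition}\label{prop:LY}
There is $\tau<1$, depending only on $G$, $\gamma$ and the base system, with the following property. For $3\le j\le q-1$ there is an $\cL$-invariant Banach space $\sB$, whose norm satisfies $\|\varphi\|_{B_j}\le\|\varphi\|_\sB\ll\|\varphi\|_{B_{j+1}}$, such that
\begin{equation}\label{eq:LY}
\|\cL^n\varphi\|_\sB\le C\tau^n\|\varphi\|_\sB+C_n\|\varphi\|_{\infty,0}.
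\end{equation}
\end{proposition}

\begin{proof}
Choose $\beta>0$ with $3(q+1)\beta\le\gamma_1$ and $e^{-\beta}>\theta$. Put $t_n=e^{-\beta n}$ and $\tau=e^{-\beta/2}$. Let $J_0=0$, and for $n\ge1$ let $J_n=\mathcal S_{t_n}$ and $\Delta_n=J_n-J_{n-1}$. We claim that
\begin{equation}\label{eq:gain}
\|\Delta_n\cL^n\varphi\|_{B_j}\ll e^{O(\delta n)}\,t_n\,\|\varphi\|_{B_{j-1}}.
\end{equation}
Write $\varphi=\varphi'+\varphi''$ with $\varphi'=J_{3n}\varphi$. By \eqref{eq:smooth} and \eqref{eq:basic},
\[
\|\Delta_n\cL^n\varphi''\|_{B_j}\ll t_n^{-2}e^{O(\delta n)}\|\varphi''\|_{B_{j-2}}\ll t_n^{-2}e^{O(\delta n)}t_n^3\|\varphi\|_{B_{j-1}}.
\]
By \eqref{eq:smooth} and Lemma \ref{lem:key},
\[
\|\Delta_n\cL^n\varphi'\|_{B_j}\ll t_n\|\cL^n\varphi'\|_{B_q}\ll t_ne^{O(\delta n)}\big(1+e^{-\gamma_1n}t_n^{-3(q+1)}\big)\|\varphi\|_{B_{j-1}}.
\]
This proves \eqref{eq:gain}. Now let $\sB$ consist of the $\varphi\in B_j$ for which
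\[
\|\varphi\|_\sB=\sup_{n\ge0}\tau^{-n}\|(1-J_n)\cL^n\varphi\|_{B_j}
\]
is finite. This is a Banach space, and the comparison of norms follows from \eqref{eq:smooth} and \eqref{eq:basic}. Since $1-J_n=(1-J_{n+1})+\Delta_{n+1}$, the bound \eqref{eq:gain} gives
\[
\|\cL\varphi\|_\sB\le\tau\|\varphi\|_\sB+C\|\varphi\|_{B_{j-1}}.
\]
We iterate this, using \eqref{eq:basic} and $\theta e^{O(\delta)}<\tau$, to get
$\|\cL^n\varphi\|_\sB\le C\tau^n\|\varphi\|_\sB+C_n\|\varphi\|_{\infty,j-1}$. Finally, \eqref{eq:smooth} gives $\|v\|_{j-1}\ll t\|v\|_j+t^{1-j}\|v\|_0$. Taking $t$ small in terms of $n$ proves \eqref{eq:LY}.
\end{proof}

Call a sequence $(\varphi_i)$ an \emph{approximate $z$-eigenvector} if $\|\varphi_i\|_\sB=1$ and $\|(\cL-z)\varphi_i\|_\sB\to0$. The representation may depend on $i$. Applying \eqref{eq:LY} with a fixed large $n$ shows that
\begin{equation}\label{eq:nonzero}
\liminf_i\|\varphi_i\|_{\infty,0}>0\qquad\text{whenever }|z|>\tau.
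\end{equation}

The next consequence plays the role of aperiodicity.

\begin{lemma}\label{lem:rigid}
Let $\Psi\colon X\times G\to\C$ be such that $D\Psi$ is bounded and Lipschitz for every monomial $D$ of order at most $4$. If $\Psi\circ F=z\Psi$ with $|z|=1$, then $\Psi$ is constant.
\end{lemma}

\begin{proof}
Let $G$ act by left translations on the bounded uniformly continuous functions on $G$, and take $j=3$ in Proposition \ref{prop:LY}. Then $\Psi\in B_4\subset\sB$ and $\cL\Psi=z^{-1}\Psi$. So \eqref{eq:LY} gives $\|\Psi\|_{C^1}\le C\|\Psi\|_\infty$, with $C$ independent of $\Psi$ and $z$.

Apply this bound to $\exp(it|\Psi|^2)$ and let $t\to\infty$. We find that $|\Psi|$ does not depend on $g$. It is thus a continuous $\sigma$-invariant function, hence a constant, which we may take to be $1$. Applying the bound to the powers of $\Psi$ shows that $\Psi$ does not depend on $g$ either. A continuous eigenfunction of a mixing shift is constant.
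\end{proof}

From now on, $\sB$ is the space of Proposition \ref{prop:LY} with $j=q-1$.

\section{The dynamics on the flag manifold}\label{sec:flag}

\subsection{Induced representations}
Let $G=KAN$ be an Iwasawa decomposition, and define $H(g)\in\fa$ by $g\in K\exp(H(g))N$. Let $M$ be the centralizer of $A$ in $K$, let $P=MAN$, and let $\cF=G/P=K/M$. Write $\rho_G$ for half the sum of the positive roots, counted with multiplicity.

Let $\varpi$ be a unitary representation of $P$ on a Hilbert space $W$. The \emph{induced representation} acts by left translations on the functions $v\colon G\to W$ with
\[
v(gp)=e^{-\rho_GH(p)}\varpi(p)^{-1}v(g)\qquad(p\in P).
\]
It is unitary for the norm of $L^2(K;W)$. By the Sobolev embedding on $K$, uniformly in $\varpi$,
\begin{equation}\label{eq:embed}
\sup_K\|Dv\|\ll\|v\|_{j+d}\qquad\text{for $D$ of order $j$.}
\end{equation}

The character $e^{i\lambda H(p)}$, $\lambda\in\fa^*$, induces the spherical principal series $\pi_\lambda$ on $L^2(\cF)$, and $\Xi(g)=\langle\pi_0(g)1,1\rangle$. We also allow small complex $\lambda$. Since $|H(g)|\ll\log\|g\|$, these representations satisfy $\|\pi_\lambda(g)\|\le\|g\|^q$. For bounded $\lambda$, the norms $\|\cdot\|_j$ are uniformly equivalent to the Sobolev norms of $\cF$. So the spaces $B_j$ do not depend on $\lambda$, although $\sB=\sB_\lambda$ may.

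Write $\cL_\lambda$ for the transfer operator, and $\hat F(x,\eta)=(\sigma x,f(x)\eta)$ for the induced map on $X\times\cF$. Then
\begin{equation}\label{eq:Llambda}
\cL_\lambda\varphi(x,\eta)=\sum_{\hat F(y,kM)=(x,\eta)}e^{u(y)+(\rho_G+i\lambda)H(f(y)k)}\,\varphi(y,kM).
\end{equation}
In particular $\cL_0$ is a positive operator, and $\cL_0^n1\gg e^{-O(\delta n)}$.

\subsection{Minimality}
We say that $f$ is \emph{minimal} if $X\times\cF$ is the only non-empty closed set $Z$ with $\hat F^{-1}Z\subset Z$.

\begin{lemma}\label{lem:transitive}
If the skew product defined by $f$ on $\Sigma\times G$ is transitive, then $f$ is minimal.
\end{lemma}

\begin{proof}
Suppose that $Z$ is as above and has non-empty complement $O$. Then $\hat F(O)\subset O$. By the Schauder--Tychonoff theorem, $Z$ carries a probability $\mathfrak m$ with $\cL_0^*\mathfrak m=\rho'\mathfrak m$, and necessarily $\rho'\ge e^{-O(\delta)}$. Fix a symbol $b$ with $\mathfrak m([b]\times\cF)>0$, and a non-empty open set $O'$ with closure in $O$.

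By transitivity, the points of $\Sigma\times\cF$ whose backward orbit projects into $O'$ infinitely often form a residual set. By the Kuratowski--Ulam theorem, there is $z\in\Sigma$ with $z_0=b$ such that $(z,\eta)$ is in this set for a dense set $\mathcal D$ of $\eta\in\cF$. Let $x^0\in X$ be the projection of $z$, and let $w_n=z_{-n}\cdots z_{-1}$. By \eqref{eq:dist}, the unstable holonomy
\[
U(x)=\lim_{n\to\infty}f_n(w_nx)f_n(w_nx^0)^{-1},\qquad x\in[b],
\]
exists and is Lipschitz. Moreover, $f_n(w_nx)^{-1}U(x)f_n(w_nx^0)$ is within $O(\theta^n)$ of the identity. So the preimages of $(x,U(x)\eta)$ and $(x^0,\eta)$ along $w_n$ are at distance $O(\theta^n)$. It follows that
\begin{equation}\label{eq:avoid}
(x,U(x)\eta)\in O\qquad\text{for all }x\in[b],\ \eta\in\mathcal D.
\end{equation}
For $v\in C(\cF)$, put $\varphi_v(x)=1_{[b]}(x)\pi_0(U(x))v$ and $\bar{\mathfrak m}(v)=\mathfrak m(\varphi_v)$. Then $\bar{\mathfrak m}$ is a non-zero positive measure on $\cF$. By \eqref{eq:avoid}, its support misses $\mathcal D$. We reach a contradiction by showing that $\bar{\mathfrak m}$ has a continuous density.

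Let $\Delta\ge0$ be the Casimir Laplacian of $K$ on $\cF$, and fix an even $j\in[d/4+2,d/4+4]$. Note that $\dim\cF<d/2$. The map $v\otimes Y_1\otimes\cdots\otimes Y_j\mapsto\mathrm d\pi_0(Y_1\cdots Y_j)v$ intertwines $\pi_0\otimes\Ad^{\otimes j}$ with $\pi_0$ and loses $j$ derivatives. It sends $v\otimes\mathsf t$ to $\Delta^{j/2}v$, for a suitable tensor $\mathsf t$. Apply Lemma \ref{lem:key} to the function $1_{[b]}(x)(\pi_0\otimes\Ad^{\otimes j})(U(x))(v\otimes\mathsf t)$. Since $q-j>\frac12\dim\cF$, we obtain for every $n$
\[
|\bar{\mathfrak m}(\Delta^{j/2}v)|=(\rho')^{-n}\,|\mathfrak m(\cL_0^n\varphi_{\Delta^{j/2}v})|\ll e^{O(\delta n)}\big(\|v\|_0+e^{-\gamma_1n}\|v\|_{q+1}\big).
\]
Let $v$ lie in the spectral subspace of $\Delta$ for $[R^2,4R^2]$, with $R\ge1$, and take $n=\lceil(q+1)\gamma_1^{-1}\log R\rceil$. For small $\delta$ the right side is $\ll R\|v\|_0$. So the projection of $\bar{\mathfrak m}$ to this subspace has $L^2$ norm $\ll R^{1-j}$. Hence $\bar{\mathfrak m}\in H^{j-2}(\cF)\subset C(\cF)$.
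\end{proof}

The following criterion provides examples. It does not use the smoothing property.

\begin{lemma}\label{lem:blender}
There are a compact set $\mathcal C\subset G$ and $\varepsilon_1>0$, depending only on $G$, such that $f$ is minimal if the following hold.
\begin{enumerate}
\item The left side of \eqref{eq:dist} is always at most $\varepsilon_1$.
\item For all $x\in X$ and $g\in\mathcal C$, there is a word $w$ starting with $x_0$ such that $wx\in X$ and $\dist(f_{|w|}(wx),g)\le\varepsilon_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $\cF$ a $K$-invariant metric. Choose $g_0\in A$ and $r>0$ such that $g_0^{-1}$ is $\frac14$-Lipschitz on the ball of radius $3r$ about its fixed point $eP$. Let $\mathcal C=Kg_0K$. For any $\eta,\eta^*\in\cF$ there is $g(\eta)\in\mathcal C$ which sends $\eta$ to $\eta^*$ and whose inverse is $\frac14$-Lipschitz on $B(\eta^*,3r)$. Choose $\varepsilon_1$ so small that, whenever $\dist(g',g(\eta))\le2\varepsilon_1$ and $\dist(g'',e)\le\varepsilon_1$, the inverse of $g'$ is $\frac12$-Lipschitz on $B(\eta^*,2r)$ and $g'g''\eta\in B(\eta^*,r)$.

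Let $Z$ be closed and backward invariant, and let $(x^*,\eta^*)\in Z$. Fix any $\eta\in\cF$ and any word $W_0$ with $W_0x^*\in X$. Inductively, put $\eta_i=f_{|W_i|}(W_ix^*)\eta$, let $w_i$ be the word given by (2) for $x^*$ and $g(\eta_i)$, and let $W_{i+1}=W_iw_i$.

Fix $J$ and let $y=W_Jx^*$. Put $\eta_i'=f_{|W_i|}(y)\eta$ and $g_i'=f_{|w_i|}(\sigma^{|W_i|}y)$. By (1), for $i<J$ we have $\eta'_{i+1}=g_i'\eta_i'\in B(\eta^*,r)$, and the inverse of $g_i'$ is $\frac12$-Lipschitz on $B(\eta^*,2r)$. Pulling back $\eta^*$ and $\eta'_J$ by these maps halves their distance at each step. So the point $(y,f_{|W_J|}(y)^{-1}\eta^*)\in Z$ has second coordinate within $O_{W_0}(2^{-J})$ of $\eta$. As $W_0$, $\eta$ and $J$ are arbitrary, $Z$ is dense.
\end{proof}

\section{The leading eigenvalue}\label{sec:eigen}

In this section and the next, we also assume that $f$ is minimal.

\begin{lemma}\label{lem:compact}
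The essential spectral radius of $\cL_\lambda$ on $\sB_\lambda$ is at most $\tau$. If $\lambda_i\to0$ and $\varphi_i\in\sB_{\lambda_i}$ is an approximate $z$-eigenvector with $|z|>\tau$, then a subsequence converges uniformly to a non-zero $z$-eigenvector of $\cL_0$ in $\sB_0$.
\end{lemma}

\begin{proof}
By the theorems of Rellich and Arzel\`a--Ascoli, bounded subsets of $B_{q-1}$ are relatively compact in $C(X\times\cF)$. Hennion's theorem \cite{Hen} states that such compactness, together with \eqref{eq:LY}, bounds the essential spectral radius by $\tau$. A uniform limit of the $\varphi_i$ is non-zero by \eqref{eq:nonzero}, and it solves the eigenvalue equation. It lies in $\sB_0$ because Sobolev balls are closed in $L^2(\cF)$, so that the bound on each term in the definition of $\|\cdot\|_\sB$ passes to the limit.
\end{proof}

Let $\rho$ be the spectral radius of $\cL_0$ on $\sB_0$. Since $\delta$ is small, $\rho\ge e^{-O(\delta)}>\tau$.

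\begin{lemma}\label{lem:PF}
There are a strictly positive $h\in\sB_0$ and a probability $h^*$ of full support on $X\times\cF$ such that $\cL_0h=\rho h$, $\cL_0^*h^*=\rho h^*$ and $h^*(h)=1$.
\end{lemma}

\begin{proof}
There is an eigenvector $\varphi$ whose eigenvalue has modulus $\rho$. Then $\cL_0^n1\gg\rho^n|\varphi|$, so $(z-\cL_0)^{-1}1$ is unbounded as $z\downarrow\rho$. Thus $\rho$ is a pole of the resolvent. Its leading Laurent coefficient $\mathcal R$ is a non-zero positive operator with $\cL_0\mathcal R=\mathcal R\cL_0=\rho\mathcal R$. Take $h=\mathcal R1$, which is non-zero. Let $h^*(\varphi)$ be the value of $\mathcal R\varphi$ at a point where $h>0$. By positivity, $h^*$ extends to a measure. The zero set of $h$ and the support of $h^*$ are closed and backward invariant. By minimality, the first is empty and the second is everything. It remains to normalize.
\end{proof}

Put $\cM\psi=(\rho h)^{-1}\cL_0(h\psi)$. The value of $\cM\psi$ at a point is a convex combination of the values of $\psi$ at its preimages, with weights bounded below. In particular, $\rho^{-n}\cL_\lambda^n$ is bounded on $C(X\times\cF)$, uniformly in $n$, for real $\lambda$. We regard $h$ as a function on $X\times G$ through the induced model of $\pi_0$.

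\begin{lemma}\label{lem:induced}
Let $(\varphi_i)$ be an approximate $z$-eigenvector with $|z|\ge\rho$, for the representation induced by a unitary representation of $P$ on $W$. Then $z=\rho$. Along a subsequence, there are $e_i\in W$ with $\|e_i\|\to c>0$ such that $\varphi_i(x)(g)-h(x,g)e_i\to0$ locally uniformly on $X\times G$.
\end{lemma}

\begin{proof}
Let $\psi_i=\varphi_i/h\colon X\times G\to W$. We use \eqref{eq:embed}, the equivariance under $P$, and $q-1=d+5$. They show that the derivatives $D\psi_i$ of order at most $4$ are bounded and Lipschitz on $X\times G$, uniformly in $i$. They also show that $\cM\psi_i-(z/\rho)\psi_i\to0$ uniformly, where $\cM$ acts by the same convex combinations over preimages under $F$.

The norms $\|\psi_i\|$ are functions on $X\times\cF$. Along a subsequence they converge uniformly to a function $v$, which is non-zero by \eqref{eq:nonzero} and satisfies $|z|v\le\rho\cM v$. At a maximum of $v$, this forces $|z|=\rho$ and shows that all preimages are maxima too. By minimality, $v$ is a constant $c>0$.

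So a convex combination of vectors of norm $c+o(1)$ has norm $c+o(1)$. In a Hilbert space, each vector is then within $o(1)$ of the combination. That is, $\psi_i-(z/\rho)\,\psi_i\circ F\to0$ uniformly.

Let $e_i$ be the value of $\psi_i$ at a chosen base point of $X\times G$. Along a subsequence, $\langle\psi_i,e_i\rangle$ converges locally uniformly to a function $\Psi$ as in Lemma \ref{lem:rigid}. It satisfies $\Psi\circ F=(\rho/z)\Psi$ and equals $c^2$ at the base point. Hence $\Psi\equiv c^2$ and $z=\rho$. It follows that $\|\psi_i-e_i\|^2\to0$ locally uniformly.
\end{proof}

Apply the lemma to a constant sequence in $\pi_\lambda$, with $\lambda$ real. An eigenvector whose eigenvalue has modulus at least $\rho$ must be a multiple of $h$ as a function on $X\times G$, which forces $\lambda=0$. Since $\rho^{-n}\cL_0^n$ is bounded on continuous functions, there is no Jordan block at $\rho$. Therefore:
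\begin{itemize}
\item $\rho$ is a simple eigenvalue of $\cL_0$, and the only one of modulus $\rho$;
\item for real $\lambda\ne0$, the spectral radius of $\cL_\lambda$ is less than $\rho$.
\end{itemize}

\begin{proposition}\label{prop:pert}
There are $\kappa>0$ and $\rho_1<\rho$ such that, for complex $|\lambda|\le\kappa$,
\[
\cL_\lambda^n=\rho(\lambda)^n\cP_\lambda+O(\rho_1^n)\qquad\text{as operators }B_q\to B_{q-1}.
\]
Here $\rho(\lambda)$ and $\cP_\lambda$ are holomorphic, $\rho(0)=\rho$ and $\cP_0\varphi=h^*(\varphi)h$. At $0$, the function $\rho(\lambda)$ has zero gradient, and its Hessian on $\fa^*$ is real and negative definite.
\end{proposition}

\begin{proof}
Choose $\rho_1\in(\tau,\rho)$ such that the rest of the spectrum of $\cL_0$ lies in $\mathbb D_1=\{|z|<\rho_1\}$. Choose a disc $\mathbb D_2$ about $\rho$ whose closure is disjoint from that of $\mathbb D_1$. For small $\lambda$, the resolvent of $\cL_\lambda$ on $\sB_\lambda$ exists and is uniformly bounded outside $\mathbb D_1\cup\mathbb D_2$. Otherwise Lemma \ref{lem:compact} would produce an eigenvalue of $\cL_0$ there.

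Let $\cP_\lambda$ be the spectral projection for $\mathbb D_2$. It has finite rank, and $\|\cL_\lambda^n(1-\cP_\lambda)\|\ll\rho_1^n$. By Runge's theorem, there are polynomials $p_i$ tending uniformly to $0$ on $\overline{\mathbb D}_1$ and to $1$ on $\overline{\mathbb D}_2$. Then $p_i(\cL_\lambda)\to\cP_\lambda$ as operators $B_q\to B_{q-1}$, uniformly in $\lambda$. By \eqref{eq:Llambda}, $\cL_\lambda$ is holomorphic on $B_q$. So $\cP_\lambda\colon B_q\to B_{q-1}$ is holomorphic, and in particular it is non-zero for small $\lambda$.

Suppose its rank is at least two along a sequence $\lambda_i\to0$. In a two-dimensional invariant subspace of its range, choose a unit eigenvector $\varphi_i$ and a unit vector $\psi_i$ with $h^*(\psi_i)=0$. By Lemma \ref{lem:compact}, $h^*(\varphi_i)$ is bounded away from zero. So $\cL_{\lambda_i}\psi_i=z_i\psi_i+t_i\varphi_i$ with $z_i\in\mathbb D_2$. Moreover, $t_ih^*(\varphi_i)=h^*((\cL_{\lambda_i}-\cL_0)\psi_i)\to0$. By Lemma \ref{lem:compact} again, a subsequence of $\psi_i$ tends to a non-zero multiple of $h$, which contradicts $h^*(\psi_i)=0$. The rank is therefore one, and the eigenvalue $\rho(\lambda)=h^*(\cL_\lambda\cP_\lambda1)/h^*(\cP_\lambda1)$ is holomorphic.

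For real $\lambda$, the unitary equivalence class of $\pi_\lambda$ is invariant under the Weyl group \cite{GV}. Hence so is $\rho(\lambda)$. The Weyl group fixes no non-zero vector, so the gradient at $0$ vanishes.

Fix a real $\lambda\ne0$. Put $b(y,kM)=\lambda H(f(y)k)$, $z(t)=\rho(t\lambda)/\rho$ and $h_t=\cP_{t\lambda}1/h$. Then $h_0=1$ and $\cM(e^{itb}h_t)=z(t)h_t$. Let $v$ be the imaginary part of $\partial_th_t|_{t=0}$. Differentiating gives $\cM(b+v)=v$. So $\tilde b=b+v-v\circ\hat F$ and $\tilde h_t=e^{-itv}h_t$ satisfy
\[
\cM\tilde b=0,\qquad\cM(e^{it\tilde b}\tilde h_t)=z(t)\tilde h_t .
\]
The first derivative of $\tilde h_t$ at $0$ is $\cM$-invariant. By the maximum principle and minimality, it is constant. Differentiate twice and integrate against the $\cM$-invariant probability $h\dd h^*$. This gives
\[
z''(0)=-\int\tilde b^2\,h\dd h^*.
\]
If this vanishes, then $\tilde b=0$, and $he^{itv}$ is a continuous $\rho$-eigenfunction of $\cL_{t\lambda}$. For $t\ne0$ this is impossible: the operators $\rho^{-n}\cL_{t\lambda}^n$ are uniformly bounded on $C(X\times\cF)$ and tend to zero on the dense subspace $B_q$.
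\end{proof}

\section{Fourier transforms and the one-sided expansion}\label{sec:fourier}

We use the following standard facts; see \cite[Chapters 4 and 6]{GV} and \cite{Wal}.
\begin{enumerate}
\item[(F1)] In the Plancherel decomposition of $L^2(G)$, the representations with a $K$-fixed vector are the $\pi_\lambda$, $\lambda\in\fa^*$, with measure $c_G|\mathbf c(\lambda)|^{-2}\dd\lambda$. The orthogonal projection $\Pi$ onto the part $|\lambda|<\kappa$ commutes with translations, and
\[
\Pi v(e)=c_G\int_{|\lambda|<\kappa}\tr\pi_\lambda(v)\,|\mathbf c(\lambda)|^{-2}\dd\lambda\qquad(v\in\mathscr S).
\]
\item[(F2)] Near $0$, the density $|\mathbf c(\lambda)|^{-2}$ is a positive smooth function times $\mathbf p(\lambda)=\prod_\alpha\langle\alpha,\lambda\rangle^2$, where $\alpha$ runs over the indivisible positive roots.
\item[(F3)] For every $p$ there is $p'$ such that, for $Y\in\fa$,
\[
e^{\rho_G(Y)}\int_N\Xi(e^Y\mathsf n)(1+\log\|e^Y\mathsf n\|)^{-p'}\dd\mathsf n\ll(1+|Y|)^{-p}.
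\]
\end{enumerate}
We decrease $\kappa$ so that $Q(\lambda)=\log(\rho(\lambda)/\rho)$ satisfies $\operatorname{Re}Q(\lambda)\le-c|\lambda|^2$ for real $|\lambda|\le\kappa$.

\begin{lemma}\label{lem:gap}
For the left regular representation on $\ker\Pi$, the spectral radius of $\cL$ on $\sB$ is less than $\rho$.
\end{lemma}

\begin{proof}
Otherwise, a spectral point $z$ of maximal modulus has $|z|\ge\rho$, and it admits an approximate eigenvector $(\varphi_i)$. The regular representation $\pi$ of $G$ is induced by the regular representation of $P$, so Lemma \ref{lem:induced} applies. Fix $x$ and let $v_i=\int_K\pi(k)\varphi_i(x)\dd k\in\ker\Pi$. In the induced model, $v_i(g)-c'e^{-\rho_GH(g)}e_i\to0$ locally uniformly, for some $c'>0$. Hence
\[
\langle\pi(g)v_i,v_i\rangle/\|v_i\|^2\longrightarrow\Xi(g)\qquad\text{for every }g\in G.
\]
Take a non-zero bi-$K$-invariant function $b\ge0$ in $C_c^\infty(G)$, and put $\hat b(\lambda)=\langle\pi_\lambda(b)1,1\rangle$. By the limit above, the norm of $\pi(b)$ on $\ker\Pi$ is at least $\hat b(0)$. By (F1), it is at most $\sup_{|\lambda|\ge\kappa}|\hat b(\lambda)|$. But $\hat b$ is the Euclidean Fourier transform of the non-negative function $Y\mapsto e^{\rho_G(Y)}\int_Nb(e^Y\mathsf n)\dd\mathsf n$, which lies in $C_c^\infty(\fa)$. So this supremum is less than $\hat b(0)$, a contradiction.
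\end{proof}

\begin{proposition}\label{prop:onesided}
For Lipschitz $\Phi\colon X\times X\to\mathscr S$, the expansion \eqref{eq:main} holds with the norms $\|\Phi\|_{\theta,p_J,q}$. We have $\rho<1$ and, for a constant $C>0$,
\begin{equation}\label{eq:c0}
c_0(\Phi)=C\iiint\Phi(x,y,g)\,\big(\pi_0(g^{-1})h(y)\big)(\eta)\dd g\dd h^*(x,\eta)\dd\mu(y).
\end{equation}
In particular, $c_0(\Phi)>0$ if $\Phi\ge0$ and $\Phi\ne0$.
\end{proposition}

\begin{proof}
For $y\in X$, put $\varphi_y(x)(g)=\Phi(x,y,g^{-1})$. For the transfer operator of the regular representation,
\[
I_n(\Phi)=\int_X(\cL^n\varphi_y)(y)(e)\dd\mu(y).
\]
Split $\varphi_y=\Pi\varphi_y+(1-\Pi)\varphi_y$. By Lemma \ref{lem:gap} and the local Sobolev embedding on $G$, the second part contributes $O(\rho_2^n\|\Phi\|_{\theta,p,q})$, for some $\rho_2<\rho$ and some $p$.

For the first part we use (F1). In Iwasawa coordinates, $\pi_\lambda(\varphi_y(x))$ is the integral operator on $K/M$ with the smooth kernel
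\[
\mathcal K_{\lambda,y,k'}(x,k)=\int_{M\times\fa\times N}\Phi(x,y,k'\mathsf me^Y\mathsf nk^{-1})\,e^{(\rho_G-i\lambda)(Y)}\dd\mathsf m\dd Y\dd\mathsf n .
\]
By (F3), the map $\lambda\mapsto\mathcal K_{\lambda,y,k'}\in B_q$ is smooth. Each of its derivatives is $\ll\|\Phi\|_{\theta,p,q}$ for a suitable $p$, uniformly in $y$ and $k'$. The operator $\pi_\lambda(\cL^n\varphi_y(y))$ has the kernel $(\cL_\lambda^n\mathcal K_{\lambda,y,k'})(y,k)$. Integrating over the diagonal and applying Proposition \ref{prop:pert}, we get
\[
\tr\pi_\lambda(\cL^n\varphi_y(y))=\rho(\lambda)^n\int_K(\cP_\lambda\mathcal K_{\lambda,y,k})(y,k)\dd k+O(\rho_1^n\|\Phi\|_{\theta,p,q}).
\]
Now integrate in $y$ and $\lambda$, use (F2), and insert a cut-off equal to $1$ near $\lambda=0$. Up to an exponentially small error, $\rho^{-n}I_n(\Phi)$ equals
\[
\int_{\fa^*}e^{nQ(\lambda)}\,b(\lambda)\,\mathbf p(\lambda)\dd\lambda .
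\]
Here $b$ is smooth, compactly supported in $|\lambda|<\kappa$ and linear in $\Phi$, with $\|b\|_{C^{2J}}\ll\|\Phi\|_{\theta,p_J,q}$. Since $\cP_0=h^*(\cdot)h$, the value $b(0)$ is a positive multiple of the integral in \eqref{eq:c0}.

Substitute $\lambda=t\xi$ with $t=n^{-1/2}$. As $\dim\fa+\deg\mathbf p=\ell$, the last integral becomes $t^\ell\,\mathcal I(t)$, where
\[
\mathcal I(t)=\int_{\fa^*}\exp\big(t^{-2}Q(t\xi)\big)\,b(t\xi)\,\mathbf p(\xi)\dd\xi .
\]
We have $t^{-2}Q(t\xi)=\int_0^1(1-s)\,Q''(st\xi)(\xi,\xi)\dd s$. On the support of the integrand, this has real part at most $-c|\xi|^2$, and its $t$-derivatives are polynomially bounded in $\xi$. So $\mathcal I$ is smooth on $[-1,1]$, with $\|\mathcal I\|_{C^{2J}}\ll\|b\|_{C^{2J}}$. The substitution $\xi\mapsto-\xi$ shows that $\mathcal I$ is even. Taylor's formula at $0$ gives \eqref{eq:main}. Since $\mathcal I(0)$ is a positive multiple of $b(0)$, we also obtain \eqref{eq:c0}.

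Finally, $\pi_0$ is unitary, so $\rho\|h(x)\|_0\le\sum_{\sigma y=x}e^{u(y)}\|h(y)\|_0$. Integrating gives $\rho\le1$. If $\rho=1$, equality holds everywhere and $\|h(x)\|_0$ is constant. Strict convexity then gives $\pi_0(f_n(x))h(x)=h(\sigma^nx)$. The function $h$ is bounded above and below on $X\times\cF$, while $\max_\cF\pi_0(g)1\to\infty$ as $g\to\infty$. So all the $f_n(x)$ lie in a compact set. Then $I_n(\Phi)=1$ for all $n$ and some $\Phi\in C_c^\infty(G)$, which contradicts \eqref{eq:main}.
\end{proof}

\section{From two-sided to one-sided shifts}\label{sec:reduction}

We first reduce the cocycle, by the usual non-commutative form of Sinai's lemma.

\begin{lemma}\label{lem:sinai}
Let $f\colon\Sigma\to G$ satisfy $\|f_n\|\le C'e^{\delta n}$, with $\delta$ small. There is a $d_{\theta^{1/3}}$-Lipschitz map $R\colon\Sigma\to G$ such that $f^+=(R\circ\sigma)^{-1}fR$ depends only on the coordinates $i\ge0$. For fixed $C'$ and $\operatorname{Lip}(f)\le1$, both $\dist(R,e)$ and $\operatorname{Lip}(R)$ are $O(\operatorname{Lip}(f))$. If $f$ is $(\delta,\gamma)$-smoothing, then $f^+$ is $(\delta,\gamma')$-smoothing on $X$, where $\gamma'>0$ depends only on $\gamma$ and $\theta$.
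\end{lemma}

\begin{proof}
Let $x^*$ agree with $x$ for $i\ge0$ and have a past which depends only on $x_0$. Put $R_n(x)=f_n(x)^{-1}f_n(x^*)$. Then $\dist(R_{n+1},R_n)\ll\operatorname{Lip}(f)e^{\delta n}\theta^n$. If $x$ and $x'$ agree for $|i|\le2n$, changing one factor at a time gives $\dist(R_n(x),R_n(x'))\ll\operatorname{Lip}(f)e^{O(\delta n)}\theta^n$. So $R=\lim R_n$ satisfies the stated bounds. Moreover,
\[
f^+(x)=\lim_{n\to\infty} f_n((\sigma x)^*)^{-1}f_{n+1}(x^*),
\]
which depends only on the coordinates $i\ge0$.

Let $\bar R$ be obtained by freezing $R$ on the cylinders $|i|\le\gamma n$. Then $f_n^+(x)$ is within $O(e^{\delta n}\theta^{\gamma n/3})$ of $\bar R(\sigma^nx)^{-1}f_n(x)\bar R(x)$. For $\Phi$ and $D$ as in \eqref{eq:ibp}, the function $(D\Phi)(x,y,\bar R(y)^{-1}g\bar R(x))$ is a finite sum $\sum D'\Phi_{D'}$ over monomials of the same order. Each $\Phi_{D'}$ depends only on the coordinates $|i|\le\gamma n$, and its two norms are bounded by multiples of those of $\Phi$. So \eqref{eq:ibp} for $f$ implies \eqref{eq:ibp} for $f^+$, with $\gamma'=\gamma\min(1,\frac16|\log\theta|)$.
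\end{proof}

Next we reduce the observables. We shift both endpoints by the same time. This changes neither $n$ nor the value of $I_n$, so no term of the expansion is lost.

\begin{proposition}\label{prop:twosided}
Let $f\colon\Sigma\to G$ be $(\delta,\gamma)$-smoothing with $\delta$ small, and suppose that $f^+$ is minimal. Then \eqref{eq:main} holds with $\rho<1$, and $c_0$ is positive on non-zero non-negative observables.
\end{proposition}

\begin{proof}
Since $\Xi(g_1gg_2)\le(\|g_1\|\|g_2\|)^d\,\Xi(g)$, translations of Schwartz functions satisfy
\begin{equation}\label{eq:translate}
\|v(g_1\cdot g_2)\|_{p,j}\ll(\|g_1\|\|g_2\|)^{d+j}\big(1+\log(\|g_1\|\|g_2\|)\big)^p\,\|v\|_{p,j}.
\end{equation}
Replace $\Phi$ by $\Phi(x,y,R(y)gR(x)^{-1})$ and $\theta$ by $\theta^{1/3}$. This costs one derivative, and allows us to assume that $f=f^+$.

By freezing $x$ and $y$ on smaller and smaller cylinders, write $\Phi=\sum_{m\ge0}\Phi_m$, where $\Phi_m$ depends only on the coordinates $|i|\le m$ and
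\[
\sup_{x,y}\|\Phi_m(x,y)\|_{p,q+1}\ll\theta^m\|\Phi\|_{\theta,p,q+1}.
\]
The function
\begin{equation}\label{eq:shift}
\Psi_m(x,y,g)=\Phi_m\big(\sigma^mx,\sigma^my,f_m(y)\,g\,f_m(x)^{-1}\big)
\end{equation}
depends only on the coordinates $i\ge0$. Since $f_m(\sigma^nx)f_n(x)f_m(x)^{-1}=f_n(\sigma^mx)$, we have $I_n(\Psi_m)=I_n(\Phi_m)$ for all $n$.

Suppose that two pairs $(x,y)$ and $(x',y')$ agree in their first $i$ coordinates. If $i>2m$, only the translations in \eqref{eq:shift} differ, and by \eqref{eq:dist} they differ by $O(\theta^{i-m})$. If $i\le2m$, we use the supremum bound and $\theta^m\le\theta^{m/2}\theta^{i/4}$. In both cases, \eqref{eq:translate} gives
\[
\|\Psi_m\|_{\theta^{1/4},p,q}\ll(1+m)^p\,e^{O(\delta m)}\,\theta^{m/2}\,\|\Phi\|_{\theta,p,q+1}.
\]
The exponent $O(\delta m)$ does not depend on $p$, so these norms are summable for every $p$. Apply Proposition \ref{prop:onesided} to each $\Psi_m$, and put $c_j(\Phi)=\sum_mc_j(\Psi_m)$. This proves \eqref{eq:main}, with $q+2=d+8$ derivatives in total.

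The functional $c_0$ is non-negative, being a limit of non-negative functionals. Any non-zero $\Phi\ge0$ dominates a non-zero non-negative observable which depends on finitely many coordinates. Formula \eqref{eq:shift} turns the latter into a non-zero non-negative observable over $X$. Hence $c_0(\Phi)>0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proofs}

\begin{lemma}\label{lem:examples}
Let $a\colon\Sigma\to\fg$ be Lipschitz, and suppose that $0$ is interior to the convex hull of its averages over periodic orbits. If $\varepsilon>0$ is small and $a'$ is Lipschitz close to $a$, then the reduction $f^+$ of $f=\exp(\varepsilon a')$ is minimal. If $a'$ depends only on the coordinates $i\ge0$, then $f^+=f$.
\end{lemma}

\begin{proof}
The last claim is clear, since then $R=e$. We check the conditions of Lemma \ref{lem:blender}. By Lemma \ref{lem:sinai}, both $\dist(R,e)$ and the Lipschitz constant of $f^+$ are $O(\varepsilon)$. So condition (1) follows from \eqref{eq:dist}.

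Every vector in $\fg$ is a non-negative combination of periodic averages $\bar a$. By the Lie--Trotter formula, the elements $\exp(t\bar a)$ with $t\ge0$ therefore generate a dense semigroup of $G$. Choose finitely many products $\exp(t_j\bar a_j)\cdots\exp(t_1\bar a_1)$ such that every element of $\mathcal C$ is within $\varepsilon_1/2$ of one of them.

For each product, form a word which follows the corresponding periodic orbits for $\lfloor t_1/\varepsilon\rfloor,\dots,\lfloor t_j/\varepsilon\rfloor$ steps, with connecting words of bounded length between them and at both ends. Over one period of length $m$, the cocycle $\exp(\varepsilon a)$ multiplies to $\exp(\varepsilon m\bar a+O(\varepsilon^2))$. The shadowing errors form geometric series with sum $O(\varepsilon)$. So along this word the products of $f$, and hence those of $f^+$, are within $O(\varepsilon+\|a'-a\|_\infty)$ of the chosen product. This proves condition (2).
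\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $\gamma$ and $C_1$ from Proposition \ref{prop:random}. Choose $\delta$ so that $C_1\delta$ is small in the sense required in Sections \ref{sec:transfer}--\ref{sec:reduction}. Almost every $f$ with $\gr(f)<\delta$ is then $(C_1\delta,\gamma)$-smoothing. If $F$ is transitive, so is the conjugate skew product defined by $f^+$. By Lemmas \ref{lem:sinai} and \ref{lem:transitive}, $f^+$ is minimal, and Proposition \ref{prop:twosided} gives the expansion.

A function $a$ as in Lemma \ref{lem:examples} is obtained by prescribing its values on $d+1$ periodic orbits. The cocycles $\exp(\varepsilon a')$ of that lemma form an open set which accumulates at the trivial cocycle, and they satisfy $\gr(f)<\delta$ for small $\varepsilon$. For almost every cocycle in this set, Proposition \ref{prop:twosided} applies. By \eqref{eq:corr} and the positivity of $c_0$, the map $F$ is then transitive.

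For an Anosov diffeomorphism, smooth cocycles and Lipschitz observables lift to Lipschitz functions on $\Sigma$. Transitivity also lifts, because every cylinder contains the preimage of a non-empty open subset of the manifold. Since Proposition \ref{prop:random} covers smooth perturbations, the same proof applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Code $T$ by a mixing one-sided shift. We claim that $0$ is interior to the convex hull of the periodic averages of $a$. Otherwise, there is $\eta\ne0$ such that $a_\eta$ has non-negative average on every periodic orbit, and hence for every invariant measure. The pressure of $u-ta_\eta$ is then a convex non-increasing function of $t$ with zero derivative at $0$, so it is constant for $t\ge0$. Thus $a_\eta$ has zero variance, and it is a coboundary \cite[Chapter 4]{PP}. This contradicts the spanning condition.

For $a'$ close to $a$ and small $\varepsilon$, the cocycle $\exp(\varepsilon a')$ is therefore minimal by Lemma \ref{lem:examples}. By Proposition \ref{prop:expanding} it is $(\delta,\gamma)$-smoothing, with $\gamma$ fixed and $\delta$ as small as we wish. Proposition \ref{prop:onesided} completes the proof.
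\end{proof}

\end{document}
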